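# Quadratic Volume Preserving Maps with Positive Metric Entropy

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that in every sufficiently high dimension there is a quadratic, volume preserving map, with quadratic inverse, that has positive metric entropy. The map has a bounded, open, invariant set in which every orbit has a positive Lyapunov exponent. It also has a bounded invariant set of positive volume on which all exponents vanish. These maps come from a polynomial automorphism of $\mathbb{R}^{49}$ that has a first integral and is ergodic on each member of an open family of compact level surfaces. The main tool is a theorem on the approximation of volume preserving diffeomorphisms by polynomial automorphisms that conserve a polynomial exactly.

**AMS classification scheme numbers:**

37C40, 37A35, 37D30, 14R10

## 1 Introduction

Quadratic maps are the standard models of conservative chaos. Hénon [1] introduced the area preserving map of the plane, and Moser [2] treated the symplectic case. Lomelí and Meiss [3] studied the quadratic volume preserving maps with quadratic inverse, and proposed them as models for transport. Computations with such maps show regular and chaotic orbits, and each kind appears to fill a set of positive volume. KAM theory accounts for the regular orbits. Horseshoes do not account for the chaotic ones, because they have volume zero.

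We say that a volume preserving map of $\mathbb{R}^n$ has *positive metric entropy* if it has a bounded invariant set of positive volume on which normalized Lebesgue measure has positive entropy. Boundedness matters here, since even a linear saddle has positive Lyapunov exponents. The following is the algebraic form of the positive entropy and coexistence problems [4].

**Problem 1.1** *Is there a quadratic volume preserving map, or any volume preserving polynomial automorphism of $\mathbb{R}^n$, with positive metric entropy? Can the same map have a set of bounded, regular orbits of positive volume?*

The question is usually asked for the Hénon map, but we know of no example in the literature in any dimension or degree.

Much more is known outside the polynomial class. Coexistence was obtained for smooth maps by Przytycki [5] and by Hu, Pesin and Talitskaya [6], for analytic flows by Wojtkowski [7], and for analytic surface maps by Berger [8]. Berger and Turaev [9] found maps of the disk with positive metric entropy arbitrarily close to the identity. Recently the standard map was shown to have positive metric entropy for all large parameters [10, 11].

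These results do not supply polynomial examples. The standard map is transcendental and lives on a torus. A symplectic map of a ball can be approximated by polynomial automorphisms [12], but the chaotic regions in [5, 8, 9] are bounded by heteroclinic connections, which a perturbation breaks. Partial hyperbolicity on a closed manifold does survive perturbation, but a closed submanifold of $\mathbb{R}^n$ has volume zero. The closest polynomial examples are the trace maps of $\mathbb{R}^3$, which are pseudo-Anosov on one singular invariant surface [13]. This is again a set of volume zero.

In this paper we answer both questions in Problem 1.1 affirmatively. We construct a polynomial automorphism of $\mathbb{R}^{49}$ with a bounded open set that is filled by invariant hypersurfaces. On each of them the map is partially hyperbolic and ergodic. A second bounded open set contains invariant tori of positive total volume (theorem 5.1). From this map we obtain, in every large dimension, a *quadratic* volume preserving map with quadratic inverse in which chaotic and regular orbits both have positive volume (theorem 6.1).

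The idea is to approximate while conserving a polynomial exactly, so that the orbits stay confined. We use the involutions that exchange the two roots of a polynomial that is quadratic in each variable. They are classical for the Markoff–Hurwitz equation [14], and they also occur in overrelaxation algorithms [15]. We choose the polynomial so that its level surfaces have a prescribed topology. We then show that long words in the involutions approximate every exact volume preserving flow on those surfaces (theorem 4.1).

Two ideas in the proof are borrowed. The extraction of vector fields from a nondiscrete group goes back to Nakai [16]; nondiscreteness for Markoff type groups is studied in [17]. The use of brackets to generate a module of forms is due to Kaliman and Kutzschebauch [18]. A density theorem for the transcendental automorphisms of Markoff type surfaces is given in [19].

## 2 Vieta Involutions

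We begin with a family of polynomials that have many automorphisms.

**Definition 2.1** *A polynomial $P$ on $\mathbb{R}^n$ is multiquadratic if, for each coordinate $t$,*
$$P=\kappa t^2+bt+b_0,$$
*where $\kappa$ is a nonzero constant and $b,b_0$ are polynomials in the other coordinates. The Vieta involution in $t$ fixes the other coordinates and sends*
$$t\mapsto t-\kappa^{-1}\partial_tP=-t-b/\kappa .$$

A Vieta involution is a polynomial automorphism with Jacobian $-1$, and it preserves $P$.

Fix $m\ge2$ and a polynomial $p$ on $\mathbb{R}^m$ such that $p(y)\to+\infty$ as $|y|\to\infty$. We write $p_i$ and $p_{ij}$ for its partial derivatives. Let
$$d_i=\max(3,\deg_{y_i}p),\qquad n=1+\sum_{i=1}^m d_i,\qquad N=n-m\ge5 .$$
The coordinates on $\mathbb{R}^n$ are $u$ and $x_{i,a}$, with $1\le i\le m$ and $1\le a\le d_i$. We think of the $x_{i,a}$ as $d_i$ copies of $y_i$.

Let $\tilde p(x)$ be obtained from $p$ by replacing each power $y_i^k$ by $x_{i,1}\cdots x_{i,k}$, and put
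$$R(x,u)=\tilde p(x)+u\sum_{i=1}^m\big[(x_{i,2}-x_{i,1})+x_{i,1}(x_{i,3}-x_{i,2})\big].$$
This has degree at most one in each variable. Therefore, for $\varepsilon>0$, the polynomial
$$P_\varepsilon=\frac1{\varepsilon^2}\sum_{i=1}^m\sum_{a=1}^{d_i-1}(x_{i,a+1}-x_{i,a})^2+u^2+R(x,u)\tag{1}$$
is multiquadratic. Let $s_{i,a}$ and $s_u$ be its Vieta involutions, and let $G_\varepsilon$ be the group that they generate.

To study small $\varepsilon$ we make the linear change of coordinates
$$y_i=x_{i,1},\qquad v_{i,a}=\frac{x_{i,a+1}-x_{i,a}}{\varepsilon}\quad(1\le a<d_i),\qquad \xi=(v,u)\in\mathbb{R}^N .$$
Greek indices will label the $N$ components of $\xi$. Since $x_{i,a}=y_i+\varepsilon\sum_{b<a}v_{i,b}$, the function (1) becomes a polynomial $H_\varepsilon(y,\xi)$ in $\varepsilon$, $y$ and $\xi$, with
$$H_0(y,\xi)=|\xi|^2+p(y).$$

Let $R_{i,a}=\partial R/\partial x_{i,a}$. Listing only the coordinates that change, the involutions are
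$$
\begin{aligned}
s_{i,1}:&\quad y_i\mapsto y_i+2\varepsilon v_{i,1}-\varepsilon^2R_{i,1},\qquad v_{i,1}\mapsto-v_{i,1}+\varepsilon R_{i,1},\\
s_{i,a}:&\quad v_{i,a-1}\mapsto v_{i,a}-\tfrac\varepsilon2R_{i,a},\qquad v_{i,a}\mapsto v_{i,a-1}+\tfrac\varepsilon2R_{i,a}\qquad(1<a<d_i),\\
s_{i,d_i}:&\quad v_{i,d_i-1}\mapsto-v_{i,d_i-1}-\varepsilon R_{i,d_i},\\
s_u:&\quad u\mapsto-u-\varepsilon\sum_i(v_{i,1}+y_iv_{i,2}).
\end{aligned}\tag{2}
$$
Thus a word $w$ in the involutions defines a map $w_\varepsilon$ that is polynomial in $\varepsilon$. At $\varepsilon=0$ it has the form $w_0(y,\xi)=(y,\rho\xi)$, where $\rho$ is a signed permutation matrix.

The first order terms are described by the vector fields
$$Z_{i\alpha}=\xi_\alpha\frac{\partial}{\partial y_i}-\frac12p_i(y)\frac{\partial}{\partial\xi_\alpha},\qquad 
J_{\alpha\beta}=\xi_\beta\frac{\partial}{\partial\xi_\alpha}-\xi_\alpha\frac{\partial}{\partial\xi_\beta}.$$
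Both are tangent to the level sets of $H_0$.

**Lemma 2.1** *Let $w$ be a word with $w_0=id$. Then $w_\varepsilon=id+\varepsilon X_w+O(\varepsilon^2)$, where*
$$X_w=\sum_{i,\alpha}B_{i\alpha}Z_{i\alpha}+\sum_{\alpha<\beta}A_{\alpha\beta}(y)J_{\alpha\beta}.\tag{3}$$
*Here $B$ is a constant matrix and $A(y)$ is an antisymmetric matrix of polynomials.*

**Proof:**

Consider the maps
$$(y,\xi)\mapsto\big(B\xi,\;b(y)+A(y)\xi\big)\tag{4}$$
with $B$ constant and $b,A$ polynomial. They form a vector space that is closed under composition, on either side, with the maps $(y,\xi)\mapsto(y,\rho\xi)$.

At $\varepsilon=0$, each $R_{i,a}$ is a polynomial in $y$ and $u$ of degree at most one in $u$. Hence the $\varepsilon$ derivative of each map in (2) at $\varepsilon=0$ has the form (4). By the chain rule, so does $X_w$.

Differentiating $H_\varepsilon\circ w_\varepsilon=H_\varepsilon$ at $\varepsilon=0$ gives $dH_0(X_w)=0$, that is,
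$$\nabla p\cdot B\xi+2\,\xi\cdot b+2\,\xi\cdot A\xi=0 .$$
Therefore $b=-\frac12B^T\nabla p$ and $A^T=-A$. This is (3). ∎

## 3 Limits of Long Words

We now allow the length of a word to grow as $\varepsilon\to0$.

Let $\mathcal E$ be a finite set of regular values in the range of $H_0$, and let $\Sigma=H_0^{-1}(\mathcal E)$. This is a compact hypersurface, possibly disconnected. It carries the volume form $\omega$ determined by $dH_0\wedge\omega=dy\,d\xi$. Unless we say otherwise, maps and vector fields on $\Sigma$ are smooth, and convergence is in the $C^\infty$ topology.

Fix a small compact neighborhood $W$ of $\Sigma$ and put
$$\Sigma_{\varepsilon,\tau}=W\cap H_\varepsilon^{-1}(\mathcal E+\tau).$$
For small $(\varepsilon,\tau)$ this is a compact hypersurface in the interior of $W$, with a volume form $\omega_{\varepsilon,\tau}$ defined in the same way from $H_\varepsilon$. The implicit function theorem gives a smooth family of diffeomorphisms $\psi_{\varepsilon,\tau}:\Sigma\to\Sigma_{\varepsilon,\tau}$ with $\psi_{0,0}=id$. By Moser's theorem on volume forms [20], whose construction is smooth in parameters, we may assume that $\psi_{\varepsilon,\tau}^*\omega_{\varepsilon,\tau}$ is a constant multiple of $\omega$ on each component.

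At $\varepsilon=0$ the generators (2) belong to the group $O(N)$, acting on $\xi$. This group preserves $H_0$ and has connected orbits, so it preserves each component of $\Sigma$. For small $(\varepsilon,\tau)$ each generator is close to its limit and preserves $H_\varepsilon$ exactly. It therefore preserves each component of $\Sigma_{\varepsilon,\tau}$. Consequently *every* $g\in G_\varepsilon$ preserves these components, however long the word.

Moreover $g^*\omega_{\varepsilon,\tau}=(\det Dg)\,\omega_{\varepsilon,\tau}$. Thus
$$g^{[\tau]}=\psi_{\varepsilon,\tau}^{-1}\circ g\circ\psi_{\varepsilon,\tau}$$
is a diffeomorphism of $\Sigma$ that multiplies $\omega$ by $\det Dg=\pm1$.

**Definition 3.1** *The limit group $\Gamma$ is the set of diffeomorphisms $\varphi$ of $\Sigma$ for which one can choose $g_\varepsilon\in G_\varepsilon$, for all small $\varepsilon>0$, so that $g_\varepsilon^{[0]}\to\varphi$ as $\varepsilon\to0$. We denote by $\mathfrak g$ the set of vector fields $X$ on $\Sigma$ such that $\exp(tX)\in\Gamma$ for all $t$.*

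The diffeomorphisms of $\Sigma$ form a metrizable topological group, and $\varphi\in\Gamma$ means that the distance from $\varphi$ to $G_\varepsilon^{[0]}$ tends to zero. It follows that $\Gamma$ is a closed subgroup. It contains $w_0$ for every word $w$. Its elements preserve $\omega$ up to sign, so the fields in $\mathfrak g$ preserve $\omega$.

**Lemma 3.1** *The set $\mathfrak g$ is a closed Lie algebra that is invariant under $\Gamma$. It contains $X_w$ for every word with $w_0=id$.*

**Proof:**

We use the convergence of Euler's method. If diffeomorphisms $h_\delta$ of $\Sigma$ satisfy $h_\delta=id+\delta X+o(\delta)$ in every $C^r$ norm, then for $t\geq 0$
$$h_\delta^{\lfloor t/\delta\rfloor}\to\exp(tX)\qquad\text{as }\delta\to0^+.\tag{5}$$
Uniform convergence follows from the discrete Gronwall inequality. For $C^r$ convergence, apply the same inequality to the action of $h_\delta$ on $r$-jets. On compact sets this action is $id+\delta X^{(r)}+o(\delta)$, where $X^{(r)}$ generates the action of $\exp(tX)$ on $r$-jets.

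Since $\Gamma$ is a closed group, $\mathfrak g$ is closed and is invariant under $\Gamma$ and under multiplication by scalars. Let $X,Y\in\mathfrak g$. Applying (5) to $\exp(\delta X)\exp(\delta Y)$ gives $X+Y\in\mathfrak g$. Applying it to the commutator of $\exp(\sqrt\delta X)$ and $\exp(\sqrt\delta Y)$ gives $[X,Y]\in\mathfrak g$.

Finally, suppose that $w_0=id$, and let $h_\varepsilon=w_\varepsilon^{[0]}$. This is a smooth family with $h_0=id$. Differentiating $\psi_{\varepsilon,0}\circ h_\varepsilon=w_\varepsilon\circ\psi_{\varepsilon,0}$ shows that its velocity at $\varepsilon=0$ is $X_w$. By (5), the elements $w_\varepsilon^{\lfloor t/\varepsilon\rfloor}\in G_\varepsilon$ show that $\exp(tX_w)\in\Gamma$. ∎

**Lemma 3.2** *The group $\Gamma$ contains $O(N)$, and $\mathfrak g$ contains*

i) *all the fields $Z_{i\alpha}$;*

ii) *all the fields $fJ_{\alpha\beta}$, where $f(y,\xi)$ is a polynomial independent of $\xi_\alpha$ and $\xi_\beta$.*

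**Proof:**

Let $\sigma_\alpha$ be the map that changes the sign of $\xi_\alpha$. At $\varepsilon=0$ the involution $s_u$ is $\sigma_u$. For $\alpha=(i,a)$, the word
$$r_\alpha=s_{i,a+1}\cdots s_{i,d_i-1}\,s_{i,d_i}\,s_{i,d_i-1}\cdots s_{i,a+1}$$
reduces to $\sigma_\alpha$ at $\varepsilon=0$, and it fixes $y$ and $u$ for all $\varepsilon$. Thus every $\sigma_\alpha$ is in $\Gamma$.

The map $\sigma_\gamma$ reverses $Z_{i\alpha}$ if $\gamma=\alpha$, and preserves it otherwise. It reverses $A_{\alpha\beta}(y)J_{\alpha\beta}$ if $\gamma\in\{\alpha,\beta\}$, and preserves it otherwise. The projections $\prod_\gamma\frac12(1\pm\sigma_{\gamma*})$ preserve $\mathfrak g$, and applying them to (3) gives
$$\sum_iB_{i\alpha}Z_{i\alpha}\in\mathfrak g,\qquad A_{\alpha\beta}(y)J_{\alpha\beta}\in\mathfrak g\tag{6}$$
for each $\alpha$ and $\beta$. We use this for two kinds of words.

- Let $\alpha=(i,1)$ and $w=s_{i,1}r_\alpha$. Then $w_0=id$, and by (2) the $y$ component of $X_w$ is $-2\xi_\alpha\,\partial/\partial y_i$. Hence $Z_{i\alpha}\in\mathfrak g$ for this $\alpha$.

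- Write $s_u$ as $u\mapsto-u-\varepsilon\,c(y)\cdot v$, so that $c_{(i,1)}=1$ and $c_{(i,2)}=y_i$. Let $w=(r_\alpha s_u)^2$. Then $w_0=id$, and $w_\varepsilon$ sends $u$ to
$$u+\varepsilon\,c\cdot(v-\sigma_\alpha v)+O(\varepsilon^2)=u+2\varepsilon c_\alpha\xi_\alpha+O(\varepsilon^2).$$
Thus $A_{u\alpha}=2c_\alpha$. By (6), $\mathfrak g$ contains $J_{u,(i,1)}$ and $y_iJ_{u,(i,2)}$.

At $\varepsilon=0$ the involutions $s_{i,a}$ with $1<a<d_i$ permute $v_{i,1},\dots,v_{i,d_i-1}$ transitively. Hence $J_{u\alpha}\in\mathfrak g$ for all $\alpha\ne u$. These fields generate the Lie algebra of $SO(N)$, and $\sigma_u\in\Gamma$, so $O(N)\subset\Gamma$.

We may now permute all the components of $\xi$. This gives i), and it shows that $y_iJ_{\alpha\beta}\in\mathfrak g$ for all $i,\alpha,\beta$. For distinct $\alpha,\beta,\gamma$ we have
$$[h(y)J_{\alpha\gamma},\,h'(y)J_{\gamma\beta}]=\pm hh'J_{\alpha\beta},$$
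so ii) holds when $f$ depends only on $y$.

For general $f$ we use induction on the degree in $\xi$. Let $f=\xi_\gamma f_0(\xi)h(y)$, where $\xi_\gamma f_0$ is a monomial that contains neither $\xi_\alpha$ nor $\xi_\beta$. Choose a polynomial $\hat h(y)$ with $\partial\hat h/\partial y_1=h$. Since $Z_{1\gamma}$ commutes with $J_{\alpha\beta}$,
$$[Z_{1\gamma},\,f_0\hat hJ_{\alpha\beta}]=fJ_{\alpha\beta}-\frac12p_1\hat h\,\frac{\partial f_0}{\partial\xi_\gamma}J_{\alpha\beta}.$$
The left side and the last term are in $\mathfrak g$ by induction, so $fJ_{\alpha\beta}\in\mathfrak g$. ∎

## 4 Approximation of Volume Preserving Maps

The fields of lemma 3.2 suffice to generate everything that we need. Recall that a vector field $X$ on $\Sigma$ preserves volume when the form $\iota_X\omega$ is closed. It is called *exact* when this form is exact.

**Theorem 4.1** *The algebra $\mathfrak g$ contains every exact vector field on $\Sigma$. If $H_1(\Sigma;\mathbb{R})=0$, then $\Gamma$ contains every diffeomorphism of $\Sigma$ that preserves $\omega$ and is isotopic to the identity.*

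**Proof:**

For a bivector field $\pi$ on $\Sigma$, define a vector field $\Theta(\pi)$ by
$$\iota_{\Theta(\pi)}\omega=d(\iota_\pi\omega),\qquad\text{where }\iota_{X\wedge Y}=\iota_X\iota_Y .$$
Every form of degree $\dim\Sigma-2$ can be written as $\iota_\pi\omega$, so the range of $\Theta$ is the space of exact fields. If $X$ and $Y$ preserve $\omega$, Cartan's formula gives $\iota_{[X,Y]}\omega=d\,\iota_X\iota_Y\omega$, that is,
$$\Theta(X\wedge Y)=[X,Y].\tag{7}$$

Let
$$\mathcal M=\{\pi:\ \Theta(f\pi)\in\mathfrak g\ \text{ for all } f\in C^\infty(\Sigma)\}.$$
This is a closed $C^\infty(\Sigma)$-module, and it is invariant under $\Gamma$. Being closed, it is also invariant under Lie derivatives along fields of $\mathfrak g$. We will show that $\mathcal M$ contains all bivector fields.

Number the components of $\xi$ from $1$ to $N$. Every monomial in $(y,\xi)$ is a product $ff'$, where $f$ is independent of $\xi_1,\xi_2$ and $f'$ is independent of $\xi_3,\xi_4$. By (7) and lemma 3.2,
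$$\Theta(ff'\,J_{12}\wedge J_{34})=[fJ_{12},f'J_{34}]\in\mathfrak g .$$
Polynomials are dense in $C^\infty(\Sigma)$, so $J_{12}\wedge J_{34}\in\mathcal M$.

Now take the Lie derivative of this bivector along $Z_{i1}$, and then along $Z_{j3}$. The brackets that occur are
$$[Z_{i1},J_{12}]=-Z_{i2},\quad [Z_{i1},J_{34}]=0,\quad [Z_{j3},J_{34}]=-Z_{j4},\quad [Z_{j3},Z_{i2}]=-\tfrac12p_{ij}J_{23}.$$
We can also apply any element of $O(N)$ to the results. For $e,e'\in\mathbb{R}^N$, regarded as vectors in the $\xi$ directions, put
$$J(e,e')=(e'\cdot\xi)e-(e\cdot\xi)e',\qquad Z_i(e)=(e\cdot\xi)\frac{\partial}{\partial y_i}-\frac12p_i\,e .$$
We conclude that, for any orthonormal $e_1,\dots,e_4$, the module $\mathcal M$ contains
$$J(e_1,e_2)\wedge J(e_3,e_4),\tag{8}$$
$$Z_i(e_2)\wedge J(e_3,e_4),\tag{9}$$
$$Z_i(e_2)\wedge Z_j(e_4)+\tfrac12p_{ij}\,J(e_2,e_3)\wedge J(e_3,e_4).\tag{10}$$

We claim that at each point $(y,\xi)\in\Sigma$, with tangent space $T$, the values of $\mathcal M$ span $\Lambda^2T$. There are two cases.

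- $\xi\neq0$. Let $T'=\{(0,e):e\cdot\xi=0\}\subset T$. Projection to the $y$ component identifies $T/T'$ with $\mathbb{R}^m$, and the fields $J$ take values in $T'$.

  Let $e_1,e_3$ be any orthonormal pair perpendicular to $\xi$. Choose a unit vector $e$ perpendicular to $e_1$, $e_3$ and $\xi$, and let $e_2,e_4=(\xi/|\xi|\pm e)/\sqrt2$. With $\lambda=|\xi|/\sqrt2$, we have at this point
  $$J(e_1,e_2)=\lambda e_1,\qquad J(e_3,e_4)=\lambda e_3 .$$
  The $y$ components of $Z_i(e_2)$ and $Z_j(e_4)$ are $\lambda\,\partial/\partial y_i$ and $\lambda\,\partial/\partial y_j$.

  Thus the bivectors (8) span $\Lambda^2T'$. Modulo $\Lambda^2T'$, the bivectors (9) span $T\wedge T'$. Modulo $T\wedge T'$, the bivectors (10) span $\Lambda^2T$.

- $\xi=0$. The point is regular for $H_0$, so $p_i(y)\ne0$ for some $i$. The flow of $Z_{i1}$ carries it to a point with $\xi\ne0$. This flow preserves $\mathcal M$, so the claim follows from the first case.

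By the claim and a partition of unity, $\mathcal M$ contains all bivector fields. This proves the first statement.

For the second, let $\varphi$ preserve $\omega$ and be isotopic to the identity. By [20] we can choose the isotopy to preserve $\omega$. Let $X_t$ be its generating field. By Poincaré duality, $H^{\dim\Sigma-1}(\Sigma;\mathbb{R})\cong H_1(\Sigma;\mathbb{R})=0$, so each $X_t$ is exact and belongs to $\mathfrak g$. By Euler's method, $\varphi$ is the limit as $k\to\infty$ of
$$\exp\left(\tfrac1kX_{(k-1)/k}\right)\circ\cdots\circ\exp\left(\tfrac1kX_{0}\right)\in\Gamma .$$
Hence $\varphi\in\Gamma$. ∎

The next statement passes from a hypersurface to an open subset of $\mathbb{R}^n$.

**Corollary 4.1** *Suppose that $H_1(\Sigma;\mathbb{R})=0$. Let $\mathcal U$ be an open set in the group of diffeomorphisms of $\Sigma$ that preserve $\omega$, and suppose that some element of $\mathcal U$ is isotopic to the identity. Then for every small $\varepsilon>0$ there are $g\in G_\varepsilon$ and $\tau_0>0$ such that $\det Dg=1$ and*
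$$g^{[\tau]}\in\mathcal U\qquad\text{for all }|\tau|<\tau_0 .$$

**Proof:**

By theorem 4.1 there are $g_\varepsilon\in G_\varepsilon$ such that $g_\varepsilon^{[0]}$ converges to an element of $\mathcal U$. For small $\varepsilon$ the map $g_\varepsilon^{[0]}$ preserves orientation. Hence $\det Dg_\varepsilon=1$ and $g_\varepsilon^{[0]}\in\mathcal U$. Fix such an $\varepsilon$ and let $g=g_\varepsilon$. The maps $g^{[\tau]}$ preserve $\omega$ and depend continuously on $\tau$, so they remain in $\mathcal U$ for small $\tau$. ∎

## 5 Dynamics

By corollary 4.1, it is enough to find level surfaces that support chaotic and regular motion in a way that persists under perturbation.

### 5.1 The level surfaces

Identify $\mathbb{R}^6$ with $\mathbb{C}^3$ and let
$$q(z)=\big(z_1^2+z_2^3+z_3^7,\ |z|^2-1\big)\in\mathbb{C}\times\mathbb{R},\qquad p=|q|^2 .\tag{11}$$
The degrees of $p$ in the six real coordinates are $4,4,6,6,14,14$. Thus $n=49$, $N=43$, and $P_\varepsilon$ has degree $14$.

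The map $q$ is proper, and $0$ is a regular value. Indeed, the first component is a submersion away from the origin. Its zero set is invariant under the scaling $(t^{21}z_1,t^{14}z_2,t^6z_3)$, along which $|z|^2$ has positive derivative.

The set $M=q^{-1}(0)$ is the Brieskorn manifold of type $(2,3,7)$. We use two facts about it from Milnor [21]. It is a homology 3-sphere, and it is diffeomorphic to $\Pi\backslash\widetilde{SL}_2(\mathbb{R})$ for a discrete, cocompact subgroup $\Pi$.

Over a small ball about $0$, the map $q$ is a trivial fibration. Therefore every small $E>0$ is a regular value of $H_0=|q|^2+|\xi|^2$, and
$$H_0^{-1}(E)\cong M\times S^{45}.$$
We fix two such values $E_1\ne E_2$, and take $\Sigma=\Sigma_1\cup\Sigma_2$, where $\Sigma_j=H_0^{-1}(E_j)$. Then $H_1(\Sigma;\mathbb{R})=0$.

### 5.2 Chaotic orbits

Consider volume preserving diffeomorphisms of a closed, connected Riemannian manifold that have a continuous invariant splitting $E^s\oplus E^c\oplus E^u$ into nonzero bundles. Suppose that the images of unit vectors in these three bundles have lengths
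$$<\nu,\qquad\text{between }\mu\text{ and }1/\mu,\qquad>1/\nu,\tag{12}$$
respectively, where $0<\nu<\mu^2<1$. Such a map is partially hyperbolic and center bunched, and the condition is $C^1$ open. The map is *accessible* if any two points can be joined by a path made of finitely many arcs in stable and unstable manifolds. We use three results.

- (Dolgopyat and Wilkinson [22]) Among the $C^2$ volume preserving, partially hyperbolic diffeomorphisms, the accessible ones contain a set that is open and dense in the $C^1$ topology.
- (Burns and Wilkinson [23]) A $C^2$ volume preserving, accessible diffeomorphism that satisfies (12) has the Kolmogorov property. In particular, it is ergodic and mixing.
- (Avila [24]) The smooth volume preserving diffeomorphisms are $C^1$ dense in the $C^1$ volume preserving diffeomorphisms.

**Lemma 5.1** *There is a nonempty open set $\mathcal U_1$ of volume preserving diffeomorphisms of $\Sigma_1$, all isotopic to the identity, that have the Kolmogorov property and satisfy (12) with $\nu=1/2$ for a fixed metric.*

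**Proof:**

The diagonal one parameter subgroup of $\widetilde{SL}_2(\mathbb{R})$ acts on $M$ by right translations. Let $a$ be the translation corresponding to $\mathrm{diag}(2,\frac12)$. There is a frame of left invariant vector fields that $a$ multiplies by $\frac14$, $1$ and $4$. We declare this frame to be orthonormal. Then $a$ preserves volume and is isotopic to the identity.

By [20] we can identify $\Sigma_1$ with $M\times S^{45}$ so that $\omega$ is a constant multiple of the product volume. The map $a\times id$ is an isometry on its center bundle, so it satisfies (12) with $\nu=1/2$ and $\mu=9/10$. All volume preserving maps in a small $C^1$ neighborhood satisfy the same inequalities and are isotopic to the identity.

By [22], this neighborhood contains a nonempty $C^1$ open set of accessible $C^2$ maps. Let $\mathcal U_1$ consist of the smooth maps in that set. It is nonempty by [24], and its elements have the Kolmogorov property by [23]. ∎

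### 5.3 Invariant tori

For the regular orbits we use the KAM theorem for maps with one action, due to Cheng and Sun [25], Xia [26] and Herman (see [27] for the smooth case). It is needed only for the statements about coexistence.

Let $I$ be a compact interval, let $\Omega(r)=(r,r^2,\dots,r^d)$, and consider the map
$$(\theta,r)\mapsto(\theta+\Omega(r),r)\tag{13}$$
on $\mathbb{T}^d\times I$. Suppose that a smooth volume preserving embedding of $\mathbb{T}^d\times I$ into $\mathbb{T}^d\times\mathbb{R}$ is sufficiently $C^\infty$ close to (13), and that every graph over $\mathbb{T}^d$ meets its image. The theorem states that a set of positive measure is then filled by invariant $d$-tori, on each of which the map is $C^1$ conjugate to a translation.

**Lemma 5.2** *There is a nonempty open set $\mathcal U_2$ of volume preserving diffeomorphisms of $\Sigma_2$, all isotopic to the identity, for which a set of positive measure is filled by such invariant tori of dimension $47$.*

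**Proof:**

Embed $\mathbb{T}^{47}$ as a hypersurface in a coordinate ball of $\Sigma_2$. In a tubular neighborhood $\omega=b(\theta,s)\,d\theta\wedge ds$. Replacing $s$ by $r=\int_0^sb(\theta,s')\,ds'$ gives coordinates with $\omega=d\theta\wedge dr$, defined for $|r|<3\eta$, say. Let $I=[-\eta,\eta]$, and let $\chi$ be a smooth function that equals one on $I$ and vanishes for $|r|\ge2\eta$. The map
$$(\theta,r)\mapsto(\theta+\chi(r)\Omega(r),r),$$
extended by the identity, preserves $\omega$ and is isotopic to the identity. Let $\mathcal U_2$ be a small neighborhood of it.

A graph in $\mathbb{T}^{47}\times I$ separates $\Sigma_2$ into two sides. A map in $\mathcal U_2$ does not exchange these sides, since it hardly moves the tori $r=\pm2\eta$. If the graph were disjoint from its image, then the closure of one side would lie inside the image of that side. This contradicts the preservation of volume. Hence the KAM theorem applies. ∎

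### 5.4 Coexistence

**Theorem 5.1** *Let $P_\varepsilon$ be the polynomial on $\mathbb{R}^{49}$ given by (1) and (11). For every small $\varepsilon>0$ there is a polynomial automorphism $g\in G_\varepsilon$, with $\det Dg=1$, that has two disjoint, nonempty, bounded, open, invariant sets $U_1$ and $U_2$. Each is a union of compact components of level sets of $P_\varepsilon$, and the following hold.*

i) *On every level surface in $U_1$ the map $g$ has the Kolmogorov property. For every $\zeta\in U_1$,*
$$\liminf_{k\to\infty}\frac1k\log\|Dg^k(\zeta)\|\ge\log2 .$$
*The entropy of $g$ for normalized Lebesgue measure on $U_1$ is at least $\log 2$.*

ii) *Every level surface in $U_2$ contains a set of positive measure filled by invariant tori on which $g$ is conjugate to a translation. There is an invariant Borel set $U_0\subset U_2$ of positive volume on which all Lyapunov exponents vanish.*

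**Proof:**

Apply corollary 4.1 to $\mathcal U=\mathcal U_1\times\mathcal U_2$, and let
$$U_j=\bigcup_{|\tau|<\tau_0}\psi_{\varepsilon,\tau}(\Sigma_j).$$
These sets are bounded, open and invariant. On them, Lebesgue measure is the integral over $\tau$ of the measures $|\omega_{\varepsilon,\tau}|$.

On each level surface in $U_1$, the map $g$ is smoothly conjugate to an element of $\mathcal U_1$, and the conjugacy preserves the normalized measures. This gives the Kolmogorov property. The expansion along $E^u$ gives the bound on $\|Dg^k\|$. By Pesin's formula [28], the entropy on each level surface is the average of the sum of the positive exponents, so it is at least $\log2$. The entropy on $U_1$ is the average of these entropies. This proves i).

The tori in ii) come from lemma 5.2. Along such a torus, $Dg^k$ is block triangular with respect to the tangent space of the torus, the tangent space of the level surface, and $\mathbb{R}^{49}$. The three diagonal blocks are bounded uniformly in $k\in\mathbb{Z}$. For the first this follows from the conjugacy to a translation, for the third from the invariance of $dP_\varepsilon$, and for the second from $\det Dg=1$. Hence $\|Dg^k\|$ grows at most polynomially.

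Let $U_0$ be the set of points of $U_2$ at which $\frac1{|k|}\log\|Dg^k\|\to0$ as $k\to\pm\infty$. It is an invariant Borel set, and all exponents vanish on it. It meets every level surface of $U_2$ in a set of positive measure, so it has positive volume by Fubini's theorem. ∎

## 6 Quadratic Maps

It remains to exchange degree for dimension. We return to the coordinates $(x,u)$ and use two standard devices, a commutator and a cyclic product. A map is called *elementary* if it adds to one coordinate a polynomial in the others. An elementary map of degree two has an elementary inverse of degree two; it is a quadratic shear in the sense of [3] when the added polynomial is homogeneous.

**Lemma 6.1** *Let $g$ be the map of theorem 5.1, and let $\hat g=g\times id$ on $\mathbb{R}^{49}\times\mathbb{R}^{11}$. Then*
$$\hat g=f_k\circ\cdots\circ f_1,$$
*where each $f_j$ is either affine with determinant $\pm1$ or elementary of degree two.*

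**Proof:**

Since $P_\varepsilon$ has degree $14$, each Vieta involution is a change of sign followed by elementary maps $t\mapsto t+h$. Here $h$ is a constant multiple of a monomial of degree at most $13$ that does not contain $t$. Those of degree at most two already have the required form.

Call the new coordinates $\eta_1,\dots,\eta_{11}$. Let $h$ be a multiple of a monomial of degree $j\ge2$ in the old coordinates. Let $t$ be any coordinate that does not occur in $h$ and is not one of $\eta_1,\dots,\eta_{j-2}$. We show by induction on $j$ that $t\mapsto t+h$ is a composition of elementary maps of degree two.

This is clear for $j=2$. For $j>2$ write $h=t'h'$, where $t'$ is a coordinate, and consider the elementary maps
$$A:\ \eta_{j-2}\mapsto\eta_{j-2}+h',\qquad B:\ t\mapsto t+t'\eta_{j-2}.$$
The induction hypothesis applies to $A$, and $B$ has degree two. The composition $B^{-1}A^{-1}BA$ adds $t'h'$ to $t$ and fixes all other coordinates. ∎

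**Theorem 6.1** *There is an $n_0$ such that for every $n\ge n_0$ there is a quadratic map $F:\mathbb{R}^n\to\mathbb{R}^n$, with $\det DF=1$ and with quadratic inverse, that has the following properties.*

i) *There are a nonempty, bounded, open, invariant set $V_1$ and a constant $\lambda>0$ such that*
$$\liminf_{j\to\infty}\frac1j\log\|DF^j(\zeta)\|\ge\lambda\qquad\text{for every }\zeta\in V_1 .$$
*The entropy of $F$ for normalized Lebesgue measure on $V_1$ is at least $\log2$.*

ii) *There is a bounded invariant Borel set $V_0$ of positive volume on which all Lyapunov exponents of $F$ vanish.*

**Proof:**

With $f_1,\dots,f_k$ as in lemma 6.1, define a map of $(\mathbb{R}^{60})^k$ by
$$F_0(\zeta_1,\dots,\zeta_k)=\big(f_k(\zeta_k),f_1(\zeta_1),\dots,f_{k-1}(\zeta_{k-1})\big).$$
Both $F_0$ and its inverse are quadratic, and its Jacobian is a constant $\pm1$.

Let $h_1=id$ and $h_{j+1}=f_j\circ h_j$, and put $\Phi=h_1\times\cdots\times h_k$. Then
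$$\Phi^{-1}\circ F_0\circ\Phi\,(\zeta_1,\dots,\zeta_k)=\big(\hat g(\zeta_k),\zeta_1,\dots,\zeta_{k-1}\big),$$
and the $k$-th iterate of this map is $\hat g\times\cdots\times\hat g$. The map $\Phi$ is a polynomial automorphism with Jacobian $\pm1$. It therefore preserves Lebesgue measure, boundedness, and the Lyapunov exponents of bounded orbits.

Let $D$ be the open unit ball in $\mathbb{R}^{11}$. The sets
$$\Phi\big((U_1\times D)^k\big),\qquad\Phi\big((U_0\times D)^k\big)\tag{14}$$
are bounded, have positive volume, and are invariant under $F_0$. The first is open, and on it the inequality in i) holds with $\lambda=(\log2)/k$. The entropy of $F_0^k$ on this set is $k$ times that of $g$ on $U_1$, so the entropy of $F_0$ is at least $\log2$. On the second set all exponents vanish.

Finally, let $n_0=60k+1$. For $n\ge n_0$ put $F=F_0\times L$, where $L$ is a diagonal matrix of size $n-60k$ with entries $\pm1$, chosen so that $\det DF=1$. The sets $V_1$ and $V_0$ are the products of the sets (14) with the open unit ball of $\mathbb{R}^{n-60k}$. ∎

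The map $F$ belongs to the class studied in [3], so it is the composition of an affine map and a single quadratic shear. If $\varepsilon$ is chosen rational, then the coefficients of $g$ and $F$ are rational.

## 7 Conclusions

We have shown that a quadratic volume preserving map can have positive metric entropy, and that its chaotic and regular orbits can both fill bounded sets of positive volume. The chaotic set is open, and the expansion on it is uniform. The construction rests on theorem 4.1 and its corollary. When the level surface has no first homology, they transfer any open property of volume preserving maps isotopic to the identity to a polynomial automorphism, on an open family of invariant surfaces.

The result has limits. The dimension $n_0$ depends on the length of an approximating word, which we have not estimated, and we have not tried to minimize the number $49$. The method says nothing about the Hénon map or about the three dimensional normal form of [3]. It also uses a first integral to confine the orbits. As a consequence, the ergodic components of our examples have volume zero, and we do not claim that their properties persist under all quadratic perturbations.

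Two problems seem natural. One is to find a polynomial automorphism with a bounded ergodic component of positive volume. The other is to find a symplectic version of theorem 4.1, with a view to Moser's family. This would need a different supply of automorphisms, since a symplectic map that conserves a function must also commute with its Hamiltonian flow.
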